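\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\op}{\mathrm{op}}
\newcommand{\T}{{\sf T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Hel}{{\sf H}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title{The Exact Risk of Matrix Denoising\\ under Irregular, Unknown Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
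\maketitle

\begin{abstract}
We consider the estimation of an $m\times n$ matrix of rank $r$ whose entries are corrupted by
i.i.d.\ noise of unknown law, and are observed with probability $p\in(0,1]$. For smooth noise and
many observations per parameter, the optimal error is governed by the Fisher information of the
noise. We determine what replaces it beyond this regular case. Let $I(\tau)$ be the Fisher
information of the noise after convolution with ${\sf N}(0,\tau)$. For random singular vectors and
$(\log n)^4\ll r\ll n$, we prove that the minimax mean squared error per entry is asymptotic to the
solution of $\tau I(\tau)=r(m+n-r)/(pmn)$, under mild growth and tail conditions. A polynomial-time
estimator attains this error without knowing the noise law.

For full observation and uniform noise, the risk is an explicit constant times $(r/n)^2$, against the
usual order $r/n$. With a bounded number of observations per parameter, the upper bound holds for
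every noise distribution, and it is minimax for every log-concave one. The proofs rest on a state
evolution theorem for iterations of growing rank, which we derive from an entropy identity.
\end{abstract}

\section{Introduction and main results}

An unknown matrix $\Theta\in\R^{m\times n}$ of rank at most $r$ is observed through
\begin{equation}
Y_{ij}=\Theta_{ij}+W_{ij},\qquad W_{ij}\sim_{iid}P,
\end{equation}
each entry being revealed independently with probability $p=p_n\in(0,1]$. The case $p=1$ is the
denoising problem studied by Montanari, Ruan and Yan \cite{MRY}. They assume that $P$ has a smooth
density with finite Fisher information $I_W$. They show that applying an estimated score function to
each entry, and then shrinking the singular values, replaces the noise variance by $1/I_W$. For fixed
rank this is minimax optimal in operator norm, so nothing is lost by not knowing $P$.

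Their argument is a first-order Taylor expansion. It needs the estimation error to be small compared
with the scale on which the density varies. This fails for uniform or exponential noise, whose
densities jump. It also fails for any noise when there are few observations per parameter. We address
the question left open in both cases:
\begin{quote}\centering
\emph{What is the optimal error when Fisher information no longer determines it,\\
and can it still be attained without knowing the noise?}
\end{quote}

A simple calculation suggests the answer. Let $d=r(m+n-r)$ be the number of degrees of freedom, and let
$\alpha_n=pmn/d$ be the number of observations per degree of freedom. Write $\varphi_\tau$ for the
${\sf N}(0,\tau)$ density, and set
\begin{equation}
q_\tau=P*\varphi_\tau,\qquad I(\tau)=\int (q_\tau')^2/q_\tau .
\end{equation}
Suppose that we hold an estimate whose errors look like ${\sf N}(0,\tau)$ variables, independent of
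the noise. The residuals then have density $q_\tau$. Passing them through the score of $q_\tau$ gives
observations of $\Theta$ with noise variance $1/I(\tau)$. Fitting $d$ parameters to these should give a
new estimate with error $1/(\alpha_nI(\tau))$. Repeating this, we expect to reach
\begin{equation}\label{eq:taustar}
\tau_n=\tau_*(\alpha_n),\qquad \tau_*(\alpha)=\sup\{\tau>0:\ \alpha\,\tau I(\tau)\le1\},
\end{equation}
with $\sup\emptyset=0$. For every $P$, the function $I$ is continuous, positive and nonincreasing, and
$\tau I(\tau)\to1$ as $\tau\to\infty$. Hence $\tau_*(\alpha)$ is finite for $\alpha>1$.

The difficulty is that every round must reuse almost all of the data. Splitting the sample between
rounds would lose the constant, and without splitting the errors are not independent of the noise. Our
results show that the prediction is nevertheless correct.

Throughout, $m/n\to\gamma\in(0,\infty)$ and $(\log n)^4\ll r\ll n$. The signal is
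\begin{equation}\label{eq:signal}
\Theta=\sqrt{mn/r}\;U\Sigma V^\T,\qquad \Sigma={\rm diag}(\sigma_1,\dots,\sigma_r),\quad\sigma_i\ge0,
\end{equation}
where $\Sigma$ is arbitrary, and $U\in\R^{m\times r}$, $V\in\R^{n\times r}$ are independent. Either $U$
and $V$ are uniformly random with orthonormal columns (the \emph{Haar model}), or $\sqrt m\,U$ and
$\sqrt n\,V$ have i.i.d.\ entries from fixed centered sub-Gaussian laws of variance one. The loss is
${\sf L}(\widehat\Theta)=\|\widehat\Theta-\Theta\|_F^2/(mn)$.

The first result covers full observation, since $\alpha_n\to\infty$ when $p=1$.

\begin{theorem}\label{thm:dense}
Let $\alpha_n\to\infty$. There are polynomial-time estimators $\widehat\Theta_\delta$, depending only on
$(m,n,r,p)$ and on $\delta\in(0,1)$, with the following property. Assume
\begin{itemize}
\item[{\sf A1.}] $\liminf_{\tau\to0}\,cI(c\tau)/I(\tau)>1$ for every $c>1$;
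\item[{\sf A2.}] $\alpha_n\,\PP(|W|>d\sqrt{\tau_n}/\log n)\to0$.
\end{itemize}
Then for all $M,\eps>0$ and all sufficiently small $\delta$,
\begin{equation}
\sup_{\|\Sigma\|_\op\le M\sqrt{\tau_n}}\PP\big({\sf L}(\widehat\Theta_\delta)>(1+\eps)\tau_n\big)\to0 .
\end{equation}
\end{theorem}

With a bounded number of observations per parameter, no assumption on the noise is needed.

\begin{theorem}\label{thm:sparse}
Let $\alpha_n\to\alpha\in(1,\infty)$. There are polynomial-time estimators $\widehat\Theta_\delta$,
depending only on $(m,n,r,p,\delta)$, such that for every probability law $P$, all $M,\eps>0$ and all
sufficiently small $\delta$,
\begin{equation}
\sup_{\|\Sigma\|_\op\le M}\PP\big({\sf L}(\widehat\Theta_\delta)>\tau_*(\alpha)+\eps\big)\to0 .
\end{equation}
\end{theorem}

The next result shows that these errors cannot be improved, even if $P$ is known and computation is
unlimited. Let ${\sf R}_n(S)=\inf_{\widehat\Theta}\sup_{\|\Sigma\|_\op\le S}\E\,{\sf L}(\widehat\Theta)$
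be the minimax risk in the Haar model.

\begin{theorem}\label{thm:lower}
Assume $\E\log(1+|W|)<\infty$.
\begin{itemize}
\item[(a)] If $\alpha_n\to\infty$ and {\sf A1} holds, then
$\lim_{M\to\infty}\liminf_n{\sf R}_n(M\sqrt{\tau_n})/\tau_n\ge1$.
\item[(b)] If $\alpha_n\to\alpha\in(0,\infty)$, $\int_0^1I(\tau)d\tau<\infty$, and $\tau I(\tau)$ is
strictly increasing, then $\lim_{M\to\infty}\liminf_n{\sf R}_n(M)\ge\tau_*(\alpha)$.
\end{itemize}
\end{theorem}

Projecting $\widehat\Theta_\delta$ on a Frobenius ball turns Theorems \ref{thm:dense} and
\ref{thm:sparse} into bounds on the expected loss. Equation \eqref{eq:taustar} therefore gives the exact
minimax risk whenever the corresponding upper and lower bounds both apply.

\begin{remark}[Full observation]
Condition {\sf A1} holds whenever $I(\tau)\sim c\tau^{-\beta}$ at zero with $0\le\beta<1$. Since
$d/\alpha_n\gtrsim r^2$, condition {\sf A2} holds if $I_W$ and the variance are finite. It also holds if
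$I(\tau)=O(\tau^{-1/2})$ and $P$ has exponential tails.

If $I_W<\infty$ then $\tau_n\sim d/(pmn\,I_W)$. This is the analogue of \cite{MRY} for squared loss, and
it needs no further smoothness. If $P$ is uniform on $[0,1]$ and $\Phi$ is the normal distribution
function, then $q_\tau(y)=\Phi(y/\sqrt\tau)-\Phi((y-1)/\sqrt\tau)$. This gives
$I(\tau)\sim2c_*/\sqrt\tau$ with $c_*=\int\varphi_1^2/\Phi\approx0.903$, and so
\[
\tau_n\sim\frac1{4c_*^2}\Big(\frac{d}{pmn}\Big)^2 .
\]
For $m=n$ and $p=1$ this is about $1.23\,(r/n)^2$. The Gaussian benchmark with the same noise variance is
$r/(6n)$. The estimator finds the faster rate, and its constant, from the data.
\end{remark}

\begin{remark}[Few observations]
Every log-concave density satisfies the assumptions of Theorem \ref{thm:lower}(b). Indeed, its entropy is
finite, and $\rho=-q_\tau'/q_\tau$ satisfies $0\le\rho'<1/\tau$, so that
$(\tau I)'=\int\rho'(1-\tau\rho')q_\tau>0$. For Gaussian noise of variance $\sigma^2$ the risk is
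$\sigma^2/(\alpha-1)$ if $\alpha>1$, and it is unbounded in $M$ if $\alpha\le1$. Theorem \ref{thm:sparse}
also allows atoms and arbitrarily heavy tails.
\end{remark}

\begin{remark}[Scope]
As in \cite{MRY}, the signal is within a factor $M$ of the optimal error scale, and $M\to\infty$ after
$n\to\infty$. Unlike \cite{MRY}, we use squared loss, growing rank and random singular vectors. We do not
prove that Theorem \ref{thm:sparse} is optimal when $\tau I(\tau)$ is not monotone. The estimator is
polynomial-time, but it is not designed to be practical.
\end{remark}

Section \ref{sec:related} reviews earlier work, and Section \ref{sec:construction} defines the estimator.
Section \ref{sec:SE} states the state evolution theorem and two supporting lemmas. Sections
\ref{sec:lower} and \ref{sec:upper} prove the lower and the upper bounds. The results of Section
\ref{sec:SE} are proved in the appendices.

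\section{Related work}\label{sec:related}

The role of the score and of Fisher information in low-rank models was identified in
\cite{LKZ,KXZ,PWBM} for known noise. Adaptation to unknown noise is due to \cite{MRY}, and our kernel
estimate of the score follows that paper. These results concern fixed rank and regular noise. In the
scalar location model, irregular densities lead to non-Gaussian limit experiments \cite{IH}. Theorem
\ref{thm:dense} shows that a growing rank restores a Gaussian description, at a noise-dependent scale.

Fisher information of Gaussian-smoothed noise appears in high-dimensional M-estimation
\cite{BBEY,DM}, in generalized linear models \cite{BKMMZ}, and in finite-sample location estimation
\cite{GLP}. Equation \eqref{eq:taustar} has the same form as the regression bounds. Their proofs use a
design with independent entries, which is not available here.

For matrices of growing rank, closely related recursions have been obtained by non-rigorous methods.
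Kabashima et al.\ \cite{KKMSZ} derived them for bilinear models, and Maillard et al.\ \cite{MKMZ} showed
that they need correction at proportional rank. The closest recent work is by He et al.\ \cite{HCMZY}.
They alternate an entrywise and a spectral denoiser at proportional rank, with known noise, and analyze the
iteration under a Gaussian equivalence conjecture. They leave open both the conjecture and optimality. We
prove Gaussian equivalence and optimality for $r=o(n)$, for a cross-fitted iteration. This does not settle
their conjecture at proportional rank.

Matrix completion goes back to \cite{CR,KMO}. Minimax rates under noise were obtained in \cite{KLT,NW}.
Sharp constants for Gaussian noise, in a regime where $\alpha_n\to\infty$, are given in \cite{CFMY}. Recent
work has brought the sample size for exact recovery close to, and then to, the optimal order
\cite{KLLST,Hariri,YanEtAl}. These results do not give the risk at bounded $\alpha_n$, or its constant for
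irregular noise.

Several of our tools have known ancestors. Self-avoiding products are used in \cite{BLM,HS}. The lower bound
is an area argument in the style of \cite{MT,DAM}. Bounding score error by Hellinger distance is in the
spirit of \cite{JZ}. Lemma \ref{lem:CLT} is a Wasserstein central limit theorem in the borderline regime of
\cite{Zhai,Bonis}, where near-orthogonality of the summands provides the gain. Lemma \ref{lem:entropy} uses
the product structure of communication protocols \cite{BJKS}. Its use to prove state evolution appears to
be new.

\section{Construction of the adaptive estimator}\label{sec:construction}

We write $\alpha=\alpha_n$, $\bar d=d/(mn)$ and $\kappa=\sqrt{mn/r}$. Entries are indexed by $e=(i,j)$, and
$\omega_e\in\{0,1\}$ indicates whether $e$ is observed. The number $x$ clipped to $[-R,R]$ is denoted by
$[x]_R$. For matrices we use the normalized norm
\[
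\|A\|_2=\|A\|_F/\sqrt r .
\]

\paragraph{Scale.} If $\alpha_n$ is bounded, set $\hat s=1$. Otherwise let $\hat f_s$ be the kernel density
estimate of the observed entries, with kernel $\varphi_{s^2}$. Let $\hat s$ be the largest
$s\in\{2^{-j}:0\le j\le(\log n)^2\}$ with $\alpha s^2\int(\hat f_s')^2/\hat f_s\le1$, or $\hat s=1$ if there
is none. Divide the data by $\hat s$ and write $\Theta/\hat s=\kappa X$. The loss becomes
$\hat s^2\|\widehat X-X\|_2^2$.

\paragraph{Batches.} Give the entries i.i.d.\ marks $t_e$, uniform on $[0,1)$. For a finite union of
intervals $J$, \emph{batch $J$} is the collection $(\omega_e,W_e)_{t_e\in J}$. Given the marks, disjoint
batches are independent. For a matrix $Z$, called the center, and a function $\chi$, define the
pseudo-observation
\begin{equation}
\cY_J(Z,\chi)_e=Z_e+\frac{{\bf 1}\{t_e\in J\}}{\kappa\bar d\,|J|}\,\omega_e\,\chi(Y_e-\kappa Z_e).
\end{equation}

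\paragraph{Scores.} Fix $\eta,R>0$ with $R^2\eta\ge9$. For a positive density $f$ let $\rho_f=-f'/f$ and
\begin{equation}\label{eq:score}
u_f=[\rho_f]_R-\int[\rho_f]_R\,f,\qquad {\sf c}_f=-\alpha\int u_f\,f',\qquad
\chi_f=\varphi_\eta*u_f/{\sf c}_f .
\end{equation}
The score \emph{learned from batch $J$ with center $Z$} is $\chi_{\hat q}$. Here $\hat q$ is the kernel
estimate, with kernel $\varphi_\eta$, of the observed residuals $Y_e-\kappa Z_e$ in that batch.

Finally, let $\cK=\cK(R_0)$ be the convex set of matrices $Z$ such that the average of
$\exp(|\kappa Z_e|/R_0)$ along each row and each column is at most $2$.

\paragraph{Procedures.} A \emph{procedure with budget $\lambda$} uses only the entries with marks in
$[0,\lambda)$. It can be run on any set of marks of measure $\lambda$, by relabeling the marks in a
measure-preserving way. The zero estimator is a procedure with any budget. From a procedure with budget
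$\lambda$ we build a new one as follows. The parameters are integers $K,\ell$ and positive numbers
$\iota,\eta,R,R_0,\Lambda,\theta,\theta_1$.
\begin{enumerate}
\item Take disjoint intervals $J_1,\dots,J_{K+2\ell^2}$ of length $\lambda/K$, and three further intervals
$J^{(0)},J^{(1)},J^{(2)}$ of length $\iota$. The new budget is their total length.
\item For $S\subseteq S_0=\{1,\dots,K+2\ell^2\}$ with $|S|\ge K$, let $S^\flat$ consist of its $K$ smallest
elements. Run the old procedure on $\bigcup_{b\in S^\flat}J_b$, and let $Z_S$ be the Euclidean projection of
the output on $\cK$. Let $\hat\chi_S$ be the score learned from $J^{(0)}$ with center $Z_S$.
\item For $b\in S$, let $\cY_{b,S}$ be $\cY_{J_b}(Z_{S\setminus b},\hat\chi_{S\setminus b})$ with its singular
values clipped at $\Lambda$. Define the self-avoiding products
\[
\cL^S_0=\Id,\qquad
\cL^S_j=\frac1K\sum_{b\in S^\flat}\begin{pmatrix}0&\cY_{b,S}\\ \cY_{b,S}^\T&0\end{pmatrix}
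\cL^{S\setminus b}_{j-1}\qquad(|S|\ge K+j),
\]
and write $\cL^{S_0}_{2j}={\rm diag}(L_j,L_j')$.
\item Let $Q$ and $Q'$ project on the left singular vectors of $L_{\ell^2}$ and $L'_{\ell^2}$ whose singular
values exceed $\theta_1^{2\ell^2}$.
\item Let $\cY^{(i)}=\cY_{J^{(i)}}(Z_{S_0},\hat\chi_{S_0})$. Let $\Pi$ and $\Pi'$ project on the left
singular vectors of $L_\ell\cY^{(1)}Q'$ and $L'_\ell\cY^{(1)\T}Q$ whose singular values exceed
$\theta^{2\ell}$, keeping at most $2r$ of them.
\item Return $\Pi\,\cY^{(2)}\,\Pi'$.
\end{enumerate}

\paragraph{Choice of the parameters.} Enumerate all procedures with rational parameters and budget at most
$1-\delta$, starting with the zero estimator. Run as many of the first ones as can be run with a total of
$\log n$ matrix operations, projections and density estimates, up to $\log n$ procedures. Any fixed
procedure is included for large $n$. Split $[1-\delta,1)$ in two halves. Learn a score on the first half
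with center $0$, $\eta=1$ and $R=3$. Let $\check X$ be the pseudo-observation from the second half, with this
score and center $0$. Let $\widehat X$ be the output $Z$ that minimizes
$\|Z\|_F^2-2\langle\check X,Z\rangle$, and set $\widehat\Theta_\delta=\hat s\kappa\widehat X$.

\section{State evolution and additional results}\label{sec:SE}

\subsection{Setting}

From now on the data are divided by a deterministic scale $s_n$, and $P,q_\tau,I$ refer to the rescaled
noise. Thus $Y=\kappa X+W$ with $X=U\Sigma V^\T$ and $\|\Sigma\|_\op\le M$. We work along a subsequence on
which
\begin{equation}\label{eq:limit}
\alpha I(\tau)\to\cI(\tau)\quad\text{for all }\tau>0,\qquad\cI\text{ continuous and positive.}
\end{equation}
Whenever scores are learned, we also assume
\begin{equation}\label{eq:tail}
\alpha\,\PP(|W|>Cd/\log n)\to0\quad\text{for some }C.
\end{equation}

If $\alpha_n$ converges, both conditions hold with $s_n=1$. If $\alpha_n\to\infty$ we take
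$s_n\asymp\sqrt{\tau_n}$, and \eqref{eq:tail} follows from {\sf A2}. In the original units, {\sf A1} with
$c=2$ and the monotonicity of $I$ give $\beta,\tau_1>0$ such that
\begin{equation}\label{eq:power}
\tau I(\tau)\le2(\tau/\tau')^\beta\,\tau'I(\tau')\qquad(\tau\le\tau'\le\tau_1).
\end{equation}
Hence $\tau_n\to0$, $\alpha_n\tau_nI(\tau_n)=1$, and $\tau_n$ is at least a negative power of $n$. By Helly's
theorem, \eqref{eq:limit} holds along subsequences. By {\sf A1}, the function $\tau\cI(\tau)$ is strictly
increasing. This forces the nonincreasing function $\cI$ to be continuous.

We let $G$ denote a standard normal variable, and $\gamma_1,\gamma_2$ the limits of $m/(m+n)$ and $n/(m+n)$.
An event holds \emph{w.h.p.} if its probability tends to one.

\subsection{The state evolution theorem}

A left (right) \emph{source} is an $m\times r$ ($n\times r$) matrix with i.i.d.\ entries, each equal to
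$m^{-1/2}$ ($n^{-1/2}$) times a centered sub-Gaussian variable of variance one. Sources are independent of
each other and of the marks. A \emph{form} is a finite sum $g=\sum_s\Xi_sD_s$, where the $\Xi_s$ are sources on
the same side and the $D_s$ are bounded deterministic diagonal matrices. We put $\Gr(g)=\E g^\T g$, which is
diagonal. In the Haar model we write $U=\Xi(\Xi^\T\Xi)^{-1/2}$ with $\Xi$ a Gaussian source. Since
$\|U-\Xi\|_\op\to0$, we may treat $U$, and likewise $V$, as a source.

A deterministic function $\chi=\chi_n$ is a \emph{regular score} if, with $\mu(a)=\alpha\E\chi(W+a)$,
\begin{equation}\label{eq:regular}
|\chi|\le C,\qquad\alpha\,\E\big[\chi(W+a)^2+\chi'(W+a)^2\big]+|\mu(a)|+|\mu'(a)|\le C(1+a^2).
\end{equation}
For such $\chi$, a level $k$ and a fixed matrix $A$, define the centered noise matrix
\[
B_J(\chi,k,A)_e=\frac{{\bf 1}\{t_e\in J\}}{\kappa\bar d\,|J|}\,(\zeta_e-\E\zeta_e),\qquad
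\zeta_e=\omega_e\,\chi\big(W_e+[\kappa A_e]_k\big).
\]
A \emph{program} is a finite list of matrices with $r$ columns, called frames. Each frame is of one of three
types:
\begin{enumerate}
\item an initial source, independent of all batches;
\item a sum $\sum_ig_iD_i$ of earlier frames on the same side, with $D_i$ bounded, deterministic and diagonal;
\item a \emph{noise frame} $B_J(\chi,k,A)h$ or $B_J(\chi,k,A)^\T g$, where $h$ or $g$ is an earlier frame and
$A=\sum_ig_ih_i^\T$ is built from earlier frames.
\end{enumerate}
The \emph{support} of a frame is the union of the sets $J$ used to construct it. In the third case we require
$J$ to be disjoint from the supports of all the frames involved. The same batch may be used in many
instructions.

\begin{theorem}\label{thm:SE}
Fix a program. On an enlarged probability space one can add finitely many Gaussian sources, and assign a form
$g^\circ$ to every frame $g$, so that $\|g\|_\op\le C$ w.h.p.\ and $\|g-g^\circ\|_2\to0$ in probability. The
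assignment fixes the initial sources and respects linear combinations. The forms of noise frames involve only
the new sources, and they share no source if their batches are disjoint. For $g=B_J(\chi,k,A)h$,
\begin{equation}\label{eq:gram}
\Gr(g^\circ)=\frac{\gamma_1v}{|J|}\,\Gr(h^\circ)+o(1),\qquad
v=\alpha\,\E\,\chi\big(W+[\sqrt{\tau_A}\,G]_k\big)^2,
\end{equation}
where $\tau_A=\E\|A^\circ\|_2^2$ and $A^\circ=\sum_ig_i^\circ h_i^{\circ\T}$. For right noise frames, replace
$\gamma_1$ by $\gamma_2$.
\end{theorem}

Forms satisfy $\|g^\T g'-\E g^\T g'\|_\op\to0$ by Lemma \ref{lem:forms}. So the theorem determines all inner
products between frames.

\subsection{From programs to the actual iteration}

Below, objects depend on $n$ and on an accuracy index $k$. We write $Z\approx Z'$ if
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\PP(\|Z-Z'\|_2>\eps)=0\quad\text{for all }\eps>0,
\]
and similarly for scalars. In this context ``w.h.p.'' refers to the same iterated limit, and constants depend
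on neither $n$ nor $k$. A matrix is \emph{negligible} if it equals $F_1+F_2$ with $\|F_1\|_\op\approx0$ and
$F_2\approx0$. An object is \emph{free of $J$} if it is a function of the initial sources, the marks and the
batch $[0,1)\setminus J$.

\begin{lemma}\label{lem:score}
For $\tau\ge0$, the function $\chi=\chi_{q_{\tau+\eta}}$ of \eqref{eq:score} is a regular score, with
$\E\mu(\sqrt\tau G)=0$ and $\E\mu'(\sqrt\tau G)=1$. If $\tau>0$, then $v=\alpha\E\chi(W+\sqrt\tau G)^2$ satisfies
\[
\frac1{\alpha I(\tau)}\le v\le\frac1{(1-3/(R^2\eta))\,\alpha I(\tau+\eta)}.
\]
\end{lemma}

In particular, a suitable choice of $\eta$ and $R$ makes $v$ as close to $1/\cI(\tau)$ as we wish.

\begin{lemma}\label{lem:pseudo}
Let $A=g_1h_1^\T+g_2h_2^\T$ be built from frames of a program, whose forms have Gram matrices bounded uniformly
in $k$. Let $J,J^{(0)}$ be disjoint, and let $A$ and the center $Z$ be free of $J\cup J^{(0)}$. Assume that
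\[
X-Z\approx A,\qquad\|A\|_2^2\approx\tau,\qquad(X-Z)/2\in\cK\ \text{ w.h.p.}
\]
Let $\chi$ be as in Lemma \ref{lem:score}. Let $\hat\chi$ be either $\chi$ or the score learned from $J^{(0)}$
with center $Z$. Then
\[
\cY_J(Z,\hat\chi)=X+B+F,
\]
where $F$ is negligible. Given everything free of $J$, the entries of $B$ are independent and centered, with
variances $O((\log n)^2/n)$ w.h.p. Moreover:
\begin{itemize}
\item[(a)] Let $L,Q$ be free of $J$, with bounded operator norms, and let $t\ge1$. With $C$ independent of $J$
and $t$, w.h.p.
\[
\|LBQ\|_\op\le\frac C{|J|}\Big\{\frac t{\sqrt n}\big(\|L\|_\op\|Q\|_F+\|L\|_F\|Q\|_\op\big)
+e^{-t/C}\|L\|_\op\|Q\|_\op\Big\}+o(1).
\]
\item[(b)] If a frame $h$ has support disjoint from $J$ and $\Gr(h^\circ)\le C$, then
$Bh\approx B_J(\chi,k,A)h$. The same holds for the transposes.
\end{itemize}
\end{lemma}

\section{Proof of Theorem \ref{thm:lower} (lower bound)}\label{sec:lower}

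Take $s_n=\sqrt{\tau_n}$ in case (a) and $s_n=1$ in case (b). In both cases $\tau\cI(\tau)$ is strictly
increasing. The logarithmic moment makes the differential entropy $\Ent(q_\tau)$ finite, and de Bruijn's
identity gives $\partial_\tau\Ent(q_\tau)=I(\tau)/2$ \cite{WV}. Also $\Ent(q_\tau)\to\Ent(P)$ as $\tau\to0$.
Indeed, convolution increases entropy, and relative entropy with respect to the Cauchy law is lower
semicontinuous. Therefore
\begin{equation}\label{eq:phi}
\alpha\big[\Ent(q_\tau)-\Ent(P)\big]\to\phi(\tau):=\frac12\int_0^\tau\cI(x)\,dx<\infty ,
\end{equation}
where in case (a) we use \eqref{eq:power} and dominated convergence. For $\lambda\in[0,1]$ and $c>0$ define
\[
\Psi(\lambda,c)=\min_{\tau>0}\Big\{\lambda\phi(\tau)+\frac12(c\tau-1-\log\tau)\Big\}.
\]
The minimizer $\tau(\lambda,c)$ is the unique solution of $\tau(c+\lambda\cI(\tau))=1$. By the envelope theorem,
\begin{equation}\label{eq:Psi}
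\partial_\lambda\Psi=\phi(\tau(\lambda,c)),\qquad\partial_c\Psi=\tfrac12\tau(\lambda,c),\qquad
\Psi(0,c)=\tfrac12\log c,\qquad\Psi(1,c)\le\tfrac12\log c+\phi(1/c).
\end{equation}

\paragraph{The prior.} Let $U,V$ be Gaussian sources, which we reveal to the statistician. Let
$\Delta_1\in\R^{m\times r}$ and $\Delta_2\in\R^{n\times r}$ have i.i.d.\ ${\sf N}(0,1/(c_0(m+n)))$ entries. For
large $\sigma$ put
\[
X=\sigma(U+\Delta_1/\sigma)(V+\Delta_2/\sigma)^\T
=\sigma UV^\T+\Delta_1V^\T+U\Delta_2^\T+\Delta_1\Delta_2^\T/\sigma .
\]
This law is invariant under left and right rotations, so it is a mixture of Haar models. Moreover
$\|X\|_\op\le2\sigma+C(c_0)$ outside an event of exponentially small probability.

For $c\ge c_0$, consider the side information $\sqrt{(c-c_0)(m+n)}\,\Delta$ plus standard Gaussian noise, where
$\Delta=(\Delta_1,\Delta_2)$. Given this side information, $\Delta=\bar\Delta+\Delta'$ with $\bar\Delta$ known
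and $\Delta'$ having i.i.d.\ entries of variance $1/(c(m+n))$. Let ${\sf e}(c)$ be the Bayes risk for estimating
$\Delta$ in squared $\|\cdot\|_2$ norm, from $U,V$, the data and the side information.

\paragraph{An estimator for this prior.} In this paragraph the spike $\sigma$ tends to infinity with $k$, and
the scores are the deterministic ones of Lemma \ref{lem:score}. Put
$\bar X=\sigma UV^\T+\bar\Delta_1V^\T+U\bar\Delta_2^\T$. Suppose that an estimate $\widehat\Delta$ of $\Delta'$
has budget $\lambda'$ and satisfies $\widehat\Delta\approx\Delta^*$. Here $\Delta^*$ is a pair of frames whose
forms involve neither $U$ nor $V$, and $\|\Delta'-\Delta^*\|_2^2\approx\tau$. Initially $\widehat\Delta=0$ and
$\tau=1/c$. Use the center
\[
Z=\bar X+{\rm Proj}_{\cK}\big(\widehat\Delta_1V^\T+U\widehat\Delta_2^\T\big),
\]
with $R_0$ large. By Lemma \ref{lem:forms}(i), the assumptions of Lemma \ref{lem:pseudo} hold with
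$A=(\Delta'_1-\Delta^*_1)V^\T+U(\Delta_2'-\Delta_2^*)^\T$.

Take $K+1$ batches of length $\lambda'/K$. For $K$ of them, form the pseudo-observation whose center is computed
from the other $K$ batches. Call their average $\cY$, and let $\nu=v/\lambda'$. By Lemma \ref{lem:pseudo} and
Theorem \ref{thm:SE}, the pair $((\cY-\bar X)V,(\cY-\bar X)^\T U)$ is $\approx\Delta'$ plus independent Gaussian
forms with Gram matrices $\gamma_1\nu\,\Id$ and $\gamma_2\nu\,\Id$. Dividing this pair by $1+c\nu$ gives a new
estimate of the same kind, with error $(c+1/\nu)^{-1}$ and budget $\lambda'(K+1)/K$.

We can take $v$ close to $1/\cI(\tau)$, $K$ large, and all budgets close to a given $\lambda$. The iterates of
$\tau\mapsto(c+\lambda\cI(\tau))^{-1}$ starting at $1/c$ decrease to $\tau(\lambda,c)$. So finitely many steps
give an estimate with budget $\lambda$ and error arbitrarily close to $\tau(\lambda,c)$. After projecting it on a
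ball, we obtain
\begin{equation}\label{eq:ealg}
\limsup_{\sigma\to\infty}\limsup_n{\sf e}(c)\le\tau(1,c).
\end{equation}

\paragraph{Information in the data.} Let ${\sf M}$ be the mutual information between $\Delta$ and the data given
$U,V$, divided by $r(m+n)\sim d$. Cut $[0,1)$ into short intervals $J=[\lambda,\lambda+|J|)$, and apply the chain
rule given the marks and the masks. For each interval take the above center $Z$, with budget $\lambda$, $c=c_0$
and error $\tau$. Put $a=\kappa(X-Z)$. An observed entry $e$ of the batch contributes at most
$\Ent(W+a_e)-\Ent(P)$.

Fix $\eta>0$ and let $D(x)=\alpha\KL(q_\eta(\cdot-x)\,\|\,q_{\tau+2\eta})$. Add ${\sf N}(0,2\eta)$ noise, and bound
entropy by cross entropy with $q_{\tau+2\eta}$. This gives
\[
\alpha\big[\Ent(W+a_e)-\Ent(P)\big]\le\alpha\big[\Ent(q_\eta)-\Ent(P)\big]+\E(D*\varphi_\eta)(a_e).
\]
We have $q_\eta(\cdot-x)\le Ce^{Cx^2}q_{\tau+2\eta}$. Also $\KL(f\|g)\le C(1+\log\sup f/g)\Hel^2(f,g)$, where
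$\Hel^2(f,g)=\int(\sqrt f-\sqrt g)^2$. By \eqref{eq:H1}, it follows that $D(x)\le C(1+x^2)^2$. So $D*\varphi_\eta$
and its derivative grow polynomially, uniformly in $n$.

The entries of $a$ have bounded moments on average. By Lemma \ref{lem:forms}(ii), their empirical law over the
batch approaches ${\sf N}(0,\tau)$. Since
$\E(D*\varphi_\eta)(\sqrt\tau G)=\alpha[\Ent(q_{\tau+2\eta})-\Ent(q_\eta)]$, the batch contributes at most
$|J|\phi(\tau+2\eta)$ to ${\sf M}$ in the limit. Let $\eta\to0$, refine the partition and use \eqref{eq:Psi}:
\begin{equation}\label{eq:Malg}
\limsup_{\sigma\to\infty}\limsup_n{\sf M}\le\Psi(1,c_0)-\tfrac12\log c_0 .
\end{equation}

\paragraph{The area argument.} Fix $c_0<c'<c_1$. The side information at level $c_1$ alone carries
$\frac12\log(c_1/c_0)$ nats per coordinate of $\Delta$. The I-MMSE formula \cite{GSV} and the monotonicity of
${\sf e}$ therefore give
\[
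\tfrac12\log(c_1/c_0)\le{\sf M}+\tfrac12\int_{c_0}^{c_1}{\sf e}(c)\,dc
\le{\sf M}+\tfrac12(c'-c_0)\,{\sf e}(c_0)+\tfrac12\int_{c'}^{c_1}{\sf e}(c)\,dc .
\]
Apply \eqref{eq:ealg} on a finite grid of values of $c$, together with \eqref{eq:Malg} and \eqref{eq:Psi}. We obtain
\[
\tfrac12(c'-c_0)\liminf_{\sigma\to\infty}\liminf_n{\sf e}(c_0)\ge\Psi(1,c')-\Psi(1,c_0)-\phi(1/c_1).
\]
Letting $c_1\to\infty$ and then $c'\downarrow c_0$ shows that the limit on the left is at least $\tau(1,c_0)$.

It remains to pass from $\Delta$ to $X$. Let $\widehat X$ be an estimator, which we may assume to lie in a fixed
$\|\cdot\|_2$ ball. Let $P_U,P_V$ project on the column spaces of $U,V$. Estimate $\Delta$ by
$((\Id-P_U)\widehat XV,\,(\Id-P_V)\widehat X^\T U)$. When $\widehat X=X$, this differs from $\Delta$ by $o(1)$. Its
two components depend on orthogonal blocks of $\widehat X$, and $\|U\|_\op,\|V\|_\op\to1$. Hence
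$\E\|\widehat X-X\|_2^2\ge{\sf e}(c_0)-o(1)$.

As $c_0\to0$, $\tau(1,c_0)$ tends to $1$ in case (a) and to $\tau_*(\alpha)$ in case (b). This proves the bound
along every subsequence satisfying \eqref{eq:limit}. If the theorem failed, the monotonicity of ${\sf R}_n$ and a
diagonal choice of $n$ would give one such subsequence on which it fails for every $M$. \qed

\section{Proof of Theorems \ref{thm:dense} and \ref{thm:sparse} (upper bound)}\label{sec:upper}

It suffices to show that every sequence $\Sigma_n$ has a subsequence along which the claim holds. We may thus
assume \eqref{eq:limit}, and that the empirical law of the $\sigma_i$ converges to a law $\pi$ on $[0,M]$.

\subsection{One step}

Call $\tau$ \emph{attainable with budget $\lambda$} if the following holds. For each $k$ there is a procedure with
budget $\lambda$ and output $\widehat X$, and there are frames $g,h$ of a program supported in $[0,\lambda)$, such that
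\[
\widehat X\approx gh^\T,\qquad\|X-gh^\T\|_2^2\approx\tau,\qquad\Gr(g^\circ)\le2,\qquad\Gr(h^\circ)\le2M^2 .
\]
The zero estimator attains $\int\sigma^2d\pi\le M^2$ with any budget.

\begin{proposition}\label{prop:step}
Let $\tau>0$ be attainable with budget $\lambda$, let $\lambda<\lambda'\le1$, and let $\eps>0$. Along a subsequence,
some $\tau'\le(1+\eps)/(\lambda\cI(\tau))$ is attainable with budget $\lambda'$.
\end{proposition}

\begin{proof}
\emph{Parameters.} Choose $\eta,R$ and a subsequence so that the quantity $v$ of Lemma \ref{lem:score} converges to a
limit in $(0,(1+\eps)/\cI(\tau)]$. Let $\nu$ be this limit divided by $\lambda$, and set
$\theta_0^2=\nu\sqrt{\gamma_1\gamma_2}\le\nu/2$. Choose rationals with $\theta_1^2\in(0.6\nu,0.7\nu)$ and
$\theta^2\in(0.9\nu,\nu)$, such that $\theta$ is not an atom of $\pi$. Take a rational $\iota\le(\lambda'-\lambda)/4$
and $K=\lceil2\ell^2/\iota\rceil$. The new budget is then at most $\lambda'$.

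Take $R_0$ so large that $X$ and $g^\circ h^{\circ\T}$ lie in $\cK$ w.h.p., using Lemma \ref{lem:forms}(i). Then Lemma
\ref{lem:pseudo} applies to every center $Z_S$, with $A_S=U\Sigma V^\T-g_Sh_S^\T$, where $g_S,h_S$ come from the old
program run on $S^\flat$. By part (a) we can take $\Lambda=C_1K$, with $C_1$ independent of $\ell$, so that
$\|X\|_\op+\|B\|_\op\le\Lambda-1$ w.h.p.\ in each batch $J_b$. Clipping the singular values is the Euclidean projection
on an operator norm ball. So $\cY_{b,S}$ is still $X+B$ plus a negligible matrix. Note that
$\Lambda^{2\ell}=e^{O(\ell\log\ell)}$.

\emph{The products.} Start from $f_0^S=U$, and define frames
\[
f_j^S=F_j+\frac1K\sum_{b\in S^\flat}B_{J_b}(\chi,k,A_{S\setminus b})\,f_{j-1}^{S\setminus b}.
\]
For even $j$, $F_j=U\Sigma^j$. For odd $j$, $F_j=V\Sigma^j$ and the noise matrices are transposed. This is a program,
because $A_{S\setminus b}$ and $f_{j-1}^{S\setminus b}$ do not use $J_b$.

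By Theorem \ref{thm:SE}, the noise part of $f_j^S$ is asymptotically orthogonal to $U$ and $V$. Its Gram matrix is
$\gamma_1\nu$ or $\gamma_2\nu$ times that of $f_{j-1}$, according to the side. Induction on $j$, using
$\|\cY_{b,S}\|_\op\le\Lambda$ and Lemma \ref{lem:pseudo}(b), shows that $\cL_j^S$ maps $U$ to a matrix $\approx f_j^S$.

Consequently $L_jU\approx g_j$ for a frame $g_j$ with $U^\T g_j\approx\Sigma^{2j}$ and Gram matrix $D_j(\Sigma)$, up to
vanishing errors, where
\[
D_0=1,\qquad D_j(\sigma)=\sigma^{4j}+\gamma_1\nu\sigma^{4j-2}+\theta_0^4D_{j-1}(\sigma).
\]
The function $D_j$ is increasing. Put $x_i=\gamma_i\nu/\sigma^2$. Uniformly over $\sigma\ge\theta_1$,
\begin{equation}\label{eq:E}
1\le E_j(\sigma):=\frac{D_j(\sigma)}{\sigma^{4j}}\le C,\qquad\lim_{j\to\infty}E_j(\sigma)=\frac{1+x_1}{1-x_1x_2}.
\end{equation}
Symmetrically $L_j'V\approx h_j$, with functions $D_j',E_j'$ obtained by exchanging $\gamma_1$ and $\gamma_2$.

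Now start instead from an extra Gaussian source $\Xi$, with $F_j=0$. This gives
$\|L_j\Xi\|_2^2\approx\theta_0^{4j}$. Since $\Xi$ is independent of the bounded matrix $L_j$, we conclude that
$\|L_j\|_F^2/m\approx\theta_0^{4j}$, and likewise for $L_j'$. In particular
$\|Q'\|_F^2\le2n(\theta_0/\theta_1)^{4\ell^2}$ w.h.p.

Write $\cY^{(1)}=X+B+F$. Lemma \ref{lem:pseudo}(a) with $t=\ell^2$ shows that, for large $\ell$, w.h.p.
\begin{equation}\label{eq:seed}
\|L_\ell BQ'\|_\op\le C\ell^2\big(\theta_0^{2\ell}+\Lambda^{2\ell}(\theta_0/\theta_1)^{2\ell^2}\big)
+C\Lambda^{2\ell}e^{-\ell^2/C}\le\theta_1^{2\ell}.
\end{equation}

\emph{The projectors.} Fix a small $\xi>0$. Split the indices $i\le r$ into $I_+=\{\sigma_i>(1+\xi)\theta\}$,
$I_-=\{\sigma_i<\theta/(1+\xi)\}$ and the remainder $I_0$. The ratio $|I_0|/r$ is asymptotically small when $\xi$ is
small. A subscript $\pm$ will denote restriction to the columns in $I_\pm$. Let
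\[
T=L_\ell\cY^{(1)}Q',\qquad\bar g=(g_\ell^\circ)_+\Sigma_+^{-2\ell},
\]
and let $\Pi^\circ$ project on the columns of $\bar g$.

First we bound the rank of $\Pi$. Up to a negligible matrix, $T=g_\ell^\circ\Sigma V^\T Q'+L_\ell BQ'$. The columns in
$I_-$ contribute a matrix of operator norm at most $C(\theta/(1+\xi))^{2\ell}$. For large $\ell$, this and
\eqref{eq:seed} add up to less than $\theta^{2\ell}/2$. By Weyl's inequality,
${\rm rank}\,\Pi\le|I_+|+|I_0|+\eps'r$ w.h.p., for every $\eps'>0$. In particular the cap $2r$ is inactive.

Next we show that $\Pi$ nearly contains $\bar g$. Put $N=L'_{\ell^2}V_+\Sigma_+^{-2\ell^2-2\ell-1}$. The description
of $L'_{\ell^2}V$ and the definition of $Q'$ give, w.h.p.,
\[
L_\ell XN\approx\bar g,\qquad\|N\|_2\le C\big((1+\xi)\theta\big)^{-2\ell},\qquad
\|(\Id-Q')N\|_\op\le C\theta^{-2\ell}(\theta_1/\theta)^{2\ell^2}.
\]
We have $L_\ell XN=TN-L_\ell(B+F)Q'N+L_\ell X(\Id-Q')N$, and $\|(\Id-\Pi)T\|_\op\le\theta^{2\ell}$. The matrix $N$ has
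bounded operator norm, so $L_\ell FQ'N\approx0$. Therefore, w.h.p.,
\[
\|(\Id-\Pi)\bar g\|_2\le C(1+\xi)^{-2\ell}+C(\Lambda/\theta)^{2\ell}(\theta_1/\theta)^{2\ell^2},
\]
which vanishes as $\ell\to\infty$. By \eqref{eq:E} the matrix $\bar g$ is well conditioned. Hence
\[
\|\Pi-\Pi^\circ\|_2^2=\frac{{\rm rank}\,\Pi-|I_+|}{r}+2\|(\Id-\Pi)\Pi^\circ\|_2^2
\]
is arbitrarily small if $\xi$ is small, then $\ell$ is large, and then $k$ is large. The same holds for $\Pi'$.

\emph{The output.} The projectors are free of $J^{(2)}$ and have rank $o(n)$. Lemma \ref{lem:pseudo}(a) with
$t\to\infty$ gives $\Pi\cY^{(2)}\Pi'\approx\Pi X\Pi'$. This is arbitrarily close to
\[
(g_\ell)_+\,\Sigma_+^{1-4\ell}\big(E_\ell E_\ell'\big)(\Sigma_+)^{-1}\,(h_\ell)_+^\T .
\]
The last matrix is a product of two frames that satisfy the required Gram bounds. As $\ell\to\infty$ and $\xi\to0$, its
squared error tends to
\[
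\tau'=\int\sigma^2\Big[1-{\bf 1}\{\sigma>\theta\}\frac{(1-x_1x_2)^2}{(1+x_1)(1+x_2)}\Big]\pi(d\sigma).
\]
So $\tau'$ is attainable. For $\sigma\le\theta$ the integrand is at most $\theta^2\le\nu$. For $\sigma>\theta$ it is at
most $\sigma^2(x_1+x_2)=\nu$. Indeed, with $y=x_1+x_2$ and $z=x_1x_2\le y^2/4$,
\[
(1-z)^2-(1-y)(1+y+z)=y^2-3z+z^2+yz\ge0 .
\]
Thus $\tau'\le\nu$.
\end{proof}

\subsection{Conclusion}

Suppose that $(1-\delta)\tau\cI(\tau)>1$ for all $\tau\in[\bar\tau,M^2]$, where $\bar\tau>0$. By compactness there are
$\lambda<1-\delta$ and $\eps>0$ such that $(1+\eps)/(\lambda\cI(\tau))\le(1-\eps)\tau$ on this interval. Apply
Proposition \ref{prop:step} a bounded number of times, with rational budgets increasing from $\lambda$ to at most
$1-\delta$. This gives an attainable value below $\bar\tau$. Hence, w.h.p., some output $Z$ in our list has
$\|Z-X\|_2^2\le\bar\tau$.

Lemma \ref{lem:pseudo} with center $0$ gives $\check X=X+B+F$ with $F$ negligible. There are at most $\log n$ outputs.
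They have rank at most $2r$ and are free of the validation batches. By Chebyshev's inequality and a union bound,
\[
\eps_n=\max_{Z\ne0}\frac{|\langle\check X-X,Z\rangle|}{r\|Z\|_2}\to0
\]
in probability. For every output $Z$, the selection rule gives
$\|\widehat X-X\|_2^2\le\|Z-X\|_2^2+2\eps_n(\|\widehat X\|_2+\|Z\|_2)$. Thus
$\|\widehat X-X\|_2^2\le\bar\tau+o(1)$ w.h.p.

For Theorem \ref{thm:sparse} we have $s_n=1$ and $\cI=\alpha I$. We take $\bar\tau=\tau_*(\alpha)+\eps/2$, and the
assumption above holds for small $\delta$.

For Theorem \ref{thm:dense}, Lemma \ref{lem:scale} shows that, w.h.p., $\hat s$ coincides with one of finitely many
deterministic dyadic sequences $s_n\asymp\sqrt{\tau_n}$. We apply the above to each of them, with
$\bar\tau=(1+\eps/2)\lim\tau_n/s_n^2$. By {\sf A1}, $\tau\cI(\tau)\ge1+c(\eps)$ for $\tau\ge\bar\tau$, where $c(\eps)>0$
does not depend on the subsequence. Any $\delta$ with $(1-\delta)(1+c(\eps))>1$ therefore works. \qed

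\appendix

\section{Proof of Theorem \ref{thm:SE}}

\subsection{An operator norm bound}

We use the following consequence of \cite[Corollary 2.7]{BvH} and \cite[Corollary 2.2]{BBvH}. Let $Z$ be a sum of
independent centered symmetric $N\times N$ matrices, each of norm at most $\bar R$. Put
$\bar\sigma^2=\|\E Z^2\|_\op$, and let $\bar v^2$ be the operator norm of the covariance matrix of the entries of $Z$.
With probability at least $1-1/N$,
\[
\|Z\|_\op\le2\bar\sigma+C\big(\sqrt{\bar\sigma\bar v}\,\log^{3/4}N+\bar v\log^{1/2}N
+\bar R^{1/3}\bar\sigma^{2/3}\log^{2/3}N+\bar R\log N\big).
\]
Let $B$ have independent centered entries, bounded by $Cr^{-1/2}$, with variances $v_{ij}\le C(\log n)^2/n$. Let $L,Q$ be
deterministic with bounded operator norms. Apply the inequality to the symmetric dilation of $LBQ$, and recall that
$r\gg(\log n)^4$. Provided the maximum below is bounded, we get w.h.p.
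\begin{equation}\label{eq:norm}
\|LBQ\|_\op^2\le4\max\Big\{\|L\|_\op^2\max_i\sum_jv_{ij}(QQ^\T)_{jj},\
\|Q\|_\op^2\max_j\sum_iv_{ij}(L^\T L)_{ii}\Big\}+o(1).
\end{equation}

\subsection{Properties of forms}

\begin{lemma}\label{lem:forms}
Let $g$ be a left form, and let $h,h'$ be right forms with rows $h_j,h'_j$. Let $a_e$ be $\kappa$ times the vector of
$e$-th entries of finitely many matrices, each a sum of products of a left and a right form. Let $\bar a$ be centered
Gaussian with the same covariance as $a_e$, and put $w_e={\bf 1}\{t_e\in J\}/|J|$. The following hold, and so do their
transposes.
\begin{itemize}
\item[(i)] W.h.p.\ $\|h^\T h'-\E h^\T h'\|_\op=o(1)$, $\max_j|h_j|^2\le Cr/n$,
$\max_{j\ne l}|\langle h_j,h_l\rangle|\le C\sqrt{r\log n}/n$, and $gh^\T\in\cK(C)$. Here $C$ depends only on the Gram
matrices and the sub-Gaussian constants. In the Haar model, $X\in\cK(CM)$ w.h.p.
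\item[(ii)] The empirical law of $(a_e)_{t_e\in J}$ approaches the law of $\bar a$, together with all moments. For
uniformly bounded and Lipschitz functions $\psi$, in probability,
\[
\frac1{mr}\sum_i\Big\|\sum_j\big(w_{ij}\psi(a_{ij})-\E\psi(\bar a)\big)h_jh_j'^{\,\T}\Big\|_F^2\to0 .
\]
\item[(iii)] Let $a_e$ be scalar, and let $f$ be uniformly Lipschitz with $f(0)$ bounded. The matrix with entries
$\kappa^{-1}(w_ef(a_e)-\E f(\bar a)-a_e\E f'(\bar a))$ equals $F_1+F_2$, with $\|F_1\|_\op\to0$ and $\|F_2\|_2\to0$ in
probability.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A form has i.i.d.\ rows and independent sub-Gaussian entries. The first three bounds are the standard covariance and
Bernstein inequalities. Given $g$, the entries in a row of $\kappa gh^\T$ are i.i.d.\ and uniformly sub-Gaussian. A fourth
moment bound and a union bound over the rows and columns give $gh^\T\in\cK(C)$. In the Haar model, each row of $X$ is a
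Gaussian vector rescaled to norm $O(M\sqrt{r/m})$, and the same argument applies.

(ii) Entries in different rows and different columns are independent. The vector $(a_{11},a_{12},a_{21},a_{22})$ is a sum of
$r$ independent terms of size $r^{-1/2}$, and its four components are uncorrelated. By the central limit theorem, it is
asymptotically four independent copies of $\bar a$. The first claim follows by Chebyshev's inequality.

For the second, put $f_{ij}=w_{ij}\psi(a_{ij})-\E\psi(\bar a)$ and $K_{jl}=m^{-1}\sum_if_{ij}f_{il}$. Then
$\E K_{12}^2=\E f_{11}f_{12}f_{21}f_{22}+O(1/m)\to0$. The quantity to be bounded equals
$r^{-1}\sum_{j,l}K_{jl}\langle h_j,h_l\rangle\langle h_j',h_l'\rangle$. The terms $j=l$ contribute $O(r/n)$ in expectation.
Since $\E\langle h_1,h_2\rangle^4=O(r^2/n^4)$, the other terms contribute $O((\E K_{12}^2)^{1/2})$.

(iii) Let $f_2(a)=f(a)-\E f(\bar a)-a\,\E f'(\bar a)$. The matrix in question is $\kappa^{-1}((w-1)f(a)+f_2(a))$. Up to an
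arbitrarily small error in $\|\cdot\|_2$, we may replace $f_2$ by a finite Hermite sum $f_3$ with
$\E f_3(\bar a)=\E f_3'(\bar a)=0$. For $\Phi=(w-1)f(a)$ or $\Phi=f_3(a)$,
\[
\E\,{\rm tr}(\Phi^\T\Phi)^2\le Cn^3+m^2n^2\,|\E\Phi_{11}\Phi_{12}\Phi_{21}\Phi_{22}| .
\]
In the first case the last expectation vanishes, because the marks are independent of $a$.

In the second case, expand it around the Gaussian law using the moment--cumulant formula. Cumulants of order $j$ are
$O(r^{1-j/2})$. A term with cumulants of orders $j_1,\dots,j_s\ge3$ applies $\sum_ij_i$ derivatives to the product. It
vanishes unless each of the four factors is differentiated at least twice, which requires $\sum_ij_i\ge8$. This forces
$\sum_i(j_i/2-1)\ge3/2$, so the expectation is $O(r^{-3/2})$.

In both cases, the sum of the fourth powers of the singular values of $\Phi/\kappa$ has mean $O(r^2/n+r^{1/2})=o(r)$. Split
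the singular value decomposition at a level that tends to zero slowly.
\end{proof}

\subsection{A central limit theorem}

\begin{lemma}\label{lem:CLT}
Let $(\zeta_e)$ be at most $CD/\bar d$ independent centered vectors of fixed dimension, with $|\zeta_e|\le C$ and
$\E|\zeta_e|^2\le C\bar d\to0$. Let $\Gamma_e$ be linear maps into $\R^D$, of norm at most $C$, such that
\[
\bar d^{\,2}\sum_{e,e'}\|\Gamma_e^\T\Gamma_{e'}\|_\op^3=o(D).
\]
Then $Z=\sum_e\Gamma_e\zeta_e$ is within Wasserstein distance $W_2=o(\sqrt D)$ of the centered Gaussian with the same
covariance.
\end{lemma}

\begin{proof}
Let $\zeta_e'$ be independent Gaussians with the same covariances, and let $\nu_e$ be the law of $\zeta_e$ minus the law of
$\zeta'_e$. Independently for each $e$, let $\zeta^t_e$ equal $\zeta_e$ with probability $t$, and $\zeta_e'$ otherwise. Put
$Z_t=\sum_e\Gamma_e\zeta_e^t$. Let $f$ be $1$-Lipschitz, let $\eta>0$, and let $N$ be standard Gaussian in $\R^D$. Write
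$x_e(z)=\Gamma_e(z-\zeta_e^t)/\eta$. The Gaussian shift formula gives
\[
\frac d{dt}\E f(Z_t+\eta N)=\sum_e\E\int f\big(Z_t+\eta N+\eta x_e(z)\big)\nu_e(dz)
=\E\Big[f(Z_t+\eta N)\sum_e\Phi_e\Big],
\]
where $\Phi_e=\int\exp(\langle x_e(z),N\rangle-|x_e(z)|^2/2)\,\nu_e(dz)$. Averaging over $N$ alone,
\[
\E_N\Phi_e=0,\qquad\E_N\Phi_e\Phi_{e'}=\iint e^{\langle x_e(z),x_{e'}(z')\rangle}\nu_e(dz)\nu_{e'}(dz').
\]
Each $\nu_e$ annihilates polynomials of degree at most two. So we may replace the integrand by its third-order Taylor
remainder at zero, in both $z$ and $z'$. This remainder is at most
\[
C_\eta\|\Gamma_e^\T\Gamma_{e'}\|_\op^3\,|z|^3|z'|^3
\exp\big\{C_\eta(|z|^2+|z'|^2+|\zeta_e^t|^2+|\zeta_{e'}^t|^2)\big\}.
\]
Since $\bar d\to0$, for large $n$ we have $\int|z|^3e^{C_\eta|z|^2}d|\nu_e|\le C'_\eta\bar d$ and
$\E e^{2C_\eta|\zeta_e^t|^2}\le C'_\eta$. Hence $\E(\sum_e\Phi_e)^2=o(D)$.

By the Gaussian Poincar\'e inequality, $f(Z_t+\eta N)$ has variance at most $\eta^2$ in $N$. So the derivative is
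$o(\sqrt D)$, and $W_1(Z_1,Z_0)\le2\eta\sqrt D+o(\sqrt D)$. As $\eta$ is arbitrary, $W_1=o(\sqrt D)$. Both vectors have fourth
moment $O(D^2)$, and H\"older's inequality gives the same bound for $W_2$.
\end{proof}

\subsection{An entropy identity}

The next lemma is the reason why the batches can be reused.

\begin{lemma}\label{lem:entropy}
Let $\Omega_1,\Omega_2,\dots$ be finitely many independent random elements. Generate vectors sequentially by
\[
Z_l=\Phi_l(\Omega_{b(l)},Q_l)+\eps N_l ,
\]
where the $N_l$ are independent standard Gaussians and each query $Q_l$ is a function of $Z_1,\dots,Z_{l-1}$. Let $Z^b,Q^b,N^b$
collect the terms with $b(l)=b$. Let $p_b(\cdot|Q)$ be the density that $Z^b$ would have if its queries were fixed at $Q$.
Assume that $Q^b$ is independent of $(\Omega_b,N^b)$ for every $b$. Then, for any positive densities $\bar p_b$,
\[
\KL\Big({\rm Law}(Z)\,\Big\|\,\prod_b\bar p_b\Big)=\sum_b\E\,\KL\big(p_b(\cdot|Q^b)\,\|\,\bar p_b\big).
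\]
\end{lemma}

\begin{proof}
Given all the $\Omega_b$, the density of $Z$ at $z$ is a product of Gaussian densities, one for each $l$. Once $z$ is fixed,
the $l$-th factor depends only on $\Omega_{b(l)}$. Averaging over the independent $\Omega_b$ shows that $Z$ has density
$\prod_bp_b(z^b|Q^b(z))$. So the relative entropy equals $\sum_b\E\log\{p_b(Z^b|Q^b)/\bar p_b(Z^b)\}$. By the independence
assumption, the conditional density of $Z^b$ given $Q^b$ is $p_b(\cdot|Q^b)$.
\end{proof}

\subsection{Proof of the theorem}

The matrix $B_J$ is the length-weighted average of the noise matrices of the parts of $J$. After refining the batches, we may
therefore assume that any two of them are equal or disjoint. Formula \eqref{eq:gram} is preserved by this refinement.

The entries of $B_J$ are $O(r^{-1/2})$, with variances $O(1/n)$. Condition on the query and apply \eqref{eq:norm}. By
induction, all frames have bounded operator norm w.h.p.

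We also need a stability bound. Let $A,A',h,h'$ be fixed, and let $h^*$ be any matrix whose rows have squared norms at most
$Cr/n$. Computing variances with \eqref{eq:regular} gives
\begin{equation}\label{eq:stab}
\E\|B_J(\chi,k,A)h-B_J(\chi,k,A')h'\|_2^2\le C\big(\|A-A'\|_2^2+\|h-h^*\|_2^2+\|h'-h^*\|_2^2\big).
\end{equation}

\paragraph{The perturbed program.} Fix $\eps\in(0,1]$. Add to each noise frame an independent matrix with
${\sf N}(0,\eps^2/n)$ entries, regarded as part of its batch. We define the law of the forms recursively. Forms of noise
frames are Gaussian. They are independent across batches and across sides, and they have independent rows. For two left noise
frames $g_l=B_J(\chi_l,k_l,A_l)h_l$ of the same batch, we set
\begin{equation}\label{eq:cov}
\E g_l^{\circ\T}g_{l'}^\circ=\frac{mr}{d|J|}\,\E\psi_{ll'}(\bar a)\;\E h_l^{\circ\T}h_{l'}^\circ
+\eps^2\frac mn{\bf 1}\{l=l'\}\Id .
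\end{equation}
Here $\psi_{ll'}(a)=\alpha\E\chi_l(W+[a_l]_{k_l})\chi_{l'}(W+[a_{l'}]_{k_{l'}})$, and $\bar a$ is Gaussian with the covariance
of $(\kappa A^\circ_{l,e})_l$. Right frames are treated symmetrically. The functions $\psi_{ll'}$ are bounded and Lipschitz by
\eqref{eq:regular}. The covariance \eqref{eq:cov} is positive semidefinite by the Schur product theorem. Its blocks are
diagonal, so it can be realized by forms.

We prove by induction on the number of noise instructions that the frames can be coupled with these forms. By the induction
hypothesis, every query $(A_l,h_l)$ is within $o(1)$ of $(A_l^\circ,h_l^\circ)$ in $\|\cdot\|_2$, w.h.p. For $A_l$ this uses the
operator norm bounds on the frames.

\paragraph{One batch with fixed queries.} Fix the marks, and fix query values $(A^\circ_l,h^\circ_l)_l$ that satisfy Lemma
\ref{lem:forms}(i) and (ii). Stack the unperturbed answers of one batch, multiplied by $\sqrt n$, in a vector of dimension
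$D\asymp nr$. This vector equals $\sum_e\Gamma_e\zeta_e$. The vector $\zeta_e$ collects the centered variables
$\omega_e\chi_l(W_e+[\kappa A^\circ_{l,e}]_{k_l})$. Its covariance is $\bar d\,\psi_{ll'}(a_e)+O(\bar d^{\,2})$.

By Lemma \ref{lem:forms}(i), $\|\Gamma_e\|_\op\le C$. For $e\ne e'$ the product $\Gamma_e^\T\Gamma_{e'}$ vanishes unless the two
entries share a row or a column, in which case its norm is $O(\sqrt{\log n/r})$. Therefore
\[
\bar d^{\,2}\sum_{e,e'}\|\Gamma_e^\T\Gamma_{e'}\|_\op^3\le C\frac{r^2}{n^2}\Big(n^2+n^3\Big(\frac{\log n}r\Big)^{3/2}\Big)=o(D),
\]
and Lemma \ref{lem:CLT} applies.

Next compare the covariance $C_1$ of this vector with the covariance $C_2$ prescribed by \eqref{eq:cov} for $\eps=0$. The block of
$C_1$ for two left answers and row $i$ is
\[
\frac{nr}{d|J|}\sum_jw_{ij}\big(\psi_{ll'}(a_{ij})+O(\bar d)\big)h^\circ_{l,j}h_{l',j}^{\circ\T}.
\]
Blocks for different rows vanish. Each block between a left row and a right row has Frobenius norm $O(r/n)$, so these blocks
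contribute $O(r^2)=o(D)$ to $\|C_1-C_2\|_F^2$. By Lemma \ref{lem:forms}(ii), $\|C_1-C_2\|_F^2=o(D)$. By the Powers--St\o rmer
inequality, the two Gaussian laws are at squared distance
\[
W_2^2\le\|C_1^{1/2}-C_2^{1/2}\|_F^2\le\sqrt D\,\|C_1-C_2\|_F=o(D).
\]
By \eqref{eq:stab}, the conclusion extends to all fixed queries within $o(1)$ of those just considered. So, w.h.p., the actual
query values give an answer law within $W_2=o(\sqrt D)$ of the prescribed Gaussian.

\paragraph{All batches.} Modify the program so that an instruction returns only its perturbation when its input frame has
operator norm above a large constant. W.h.p.\ this changes nothing, and it ensures that $W_2^2\le CD$ for all queries. Recall that
the relative entropy between two laws convolved with ${\sf N}(0,\eps^2\Id)$ is at most $W_2^2/(2\eps^2)$.

Apply Lemma \ref{lem:entropy} conditionally on the marks and the initial sources. Its independence assumption is exactly the
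condition on supports. The expected relative entropy between the joint law of all the answers and the prescribed product Gaussian
law is therefore $o(nr)$.

Talagrand's inequality \cite{Tal} states that $W_2^2\le2\|C\|_\op\KL$ for a Gaussian reference law with covariance $C$. It yields a
coupling with $\|g-g^\circ\|_2\to0$ for all noise frames. The Gaussian law does not depend on the conditioning, so the new sources
are independent of the marks and of the initial sources. This completes the induction.

\paragraph{Removing the perturbation.} The Gram matrices are bounded uniformly in $\eps\le1$. By \eqref{eq:stab}, Lemma
\ref{lem:forms}(i) and induction, the perturbed and unperturbed frames differ by $O(\eps)+o(1)$ in probability. Let
$\eps=\eps_n\to0$ slowly enough. Since $mr/d\to\gamma_1$, formula \eqref{eq:cov} gives \eqref{eq:gram}. \qed

\section{Proofs of the lemmas on scores}

\subsection{Scalar inequalities}

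Write $I[f]=\int(f')^2/f$. We have $\Hel(f,f(\cdot-a))\le|a|\sqrt{I[f]}/2$, and $\Hel^2$ is jointly convex. Hence, for probability
laws $\pi_1,\pi_2$,
\begin{equation}\label{eq:H1}
\Hel^2(f*\pi_1,f*\pi_2)\le\tfrac14I[f]\,W_2^2(\pi_1,\pi_2).
\end{equation}
If $f$ is a convolution with $\varphi_\eta$, then $\rho_f'\le1/\eta$. Integration by parts gives
\begin{equation}\label{eq:H2}
\int\rho_f^4f=3\int\rho_f^2\rho_f'f\le\frac3\eta I[f],\qquad\text{hence}\qquad
\int[\rho_f]_R^2f\ge\Big(1-\frac3{R^2\eta}\Big)I[f].
\end{equation}
Finally, let $f_i=g_i*\varphi$ for densities $g_1,g_2$, where $\varphi=\varphi_{\eta/2}$. By Cauchy--Schwarz,
\[
(f_1'-f_2')^2\le2(f_1+f_2)\,\big\{(\varphi'^2/\varphi)*(\sqrt{g_1}-\sqrt{g_2})^2\big\}.
\]
Pointwise, $|[\rho_{f_1}]_R-[\rho_{f_2}]_R|\le(|f_1'-f_2'|+2R|f_1-f_2|)/\max(f_1,f_2)$. Therefore
\begin{equation}\label{eq:H3}
\int\frac{(f_1-f_2)^2+(f_1'-f_2')^2}{f_1+f_2}+\int\big([\rho_{f_1}]_R-[\rho_{f_2}]_R\big)^2(f_1+f_2)
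\le C_{\eta,R}\,\Hel^2(g_1,g_2).
\end{equation}

\subsection{Proof of Lemma \ref{lem:score}}

Let $q=q_{\tau+\eta}$. For a bounded function $\psi$ define
\[
S_\psi(a)=\alpha\int\psi^2\,q_\eta(\cdot-a),\qquad\mu_\psi(a)=\alpha\int\psi\,q_\eta(\cdot-a),\qquad
\bar S_\psi=\alpha\int\psi^2q .
\]
By \eqref{eq:H1} and \eqref{eq:limit}, $\alpha\Hel^2(q_\eta(\cdot-a),q)\le C(1+a^2)$. Cauchy--Schwarz then gives
\begin{gather}
S_\psi(a)\le2\bar S_\psi+C\|\psi\|_\infty^2(1+a^2),\qquad|\mu_\psi'(a)|\le CS_\psi(a)^{1/2},\label{eq:S1}\\
\Big|\mu_\psi(a)-\alpha\int\psi q\Big|\le C(1+|a|)\big(S_\psi(a)^{1/2}+\bar S_\psi^{1/2}\big).\label{eq:S2}
\end{gather}
For $\chi=\varphi_\eta*\psi$, the mean function $\mu$ equals $\mu_\psi$. Moreover $\alpha\E\chi(W+a)^2\le S_\psi(a)$ and
$\alpha\E\chi'(W+a)^2\le S_\psi(a)/\eta$. So $\chi$ is regular whenever $\|\psi\|_\infty$, $\bar S_\psi$ and $\alpha\int\psi q$ are
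bounded.

Take $\psi=u_q/{\sf c}_q$. By \eqref{eq:H2},
\[
{\sf c}_q=\alpha\int[\rho_q]_R\,\rho_q\,q\ge\alpha\int[\rho_q]_R^2\,q\ge\big(1-3/(R^2\eta)\big)\alpha I(\tau+\eta).
\]
Also $\int\psi q=0$ and $-\alpha\int\psi q'=1$. These are the two stated identities for $\mu$. Next,
$v\le\bar S_\psi\le1/{\sf c}_q$, which gives regularity and the upper bound on $v$. The lower bound follows from
$1=-\alpha\int\chi q_\tau'\le\sqrt{v\,\alpha I(\tau)}$. \qed

\subsection{Proof of Lemma \ref{lem:pseudo}}

Put $a=\kappa(X-Z)$ and $a^\circ=\kappa A^\circ$. W.h.p., every row and every column of $a$ has a bounded exponential moment, and so
$\max_e|a_e|\le C\log n$. The entries of $a^\circ$ have moments bounded uniformly in $k$. The mean square of
$a_e-[a^\circ_e]_k$ over all entries is $\approx0$.

\paragraph{The learned score.} Let $\hat\pi$ be the empirical law of all the $a_e$. Let $\hat\pi_0$ be their empirical law over the
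$N_0\asymp\alpha d$ observed entries of batch $J^{(0)}$. The mask of that batch is independent of $a$. By Lemma
\ref{lem:forms}(ii), both laws are at $W_2$ distance $\approx0$ from ${\sf N}(0,\tau)$.

Let $\hat f$ be the kernel estimate of the residuals with kernel $\varphi_{\eta/2}$. Given $a$ and the mask, its mean is
$\bar f=q_{\eta/2}*\hat\pi_0$, and its pointwise variance is at most $C\bar f/N_0$. Hence
\[
\E\,\Hel^2(\hat f,\bar f)\le\int\min\{C/N_0,\,2\bar f\}\le\frac{Cd}{N_0\log n}+2\int_{|y|>Cd/\log n}\bar f=o(1/\alpha),
\]
by \eqref{eq:tail}. Together with \eqref{eq:H1}, this gives
\begin{equation}\label{eq:kde}
\alpha\,\Hel^2(\hat f,q_{\tau+\eta/2})\approx0 .
\end{equation}
Apply \eqref{eq:H3} to $\hat q=\hat f*\varphi_{\eta/2}$ and $q=q_{\tau+\eta}$. Write $\hat u=u_{\hat q}$ and $u=u_q$. We get
$\alpha\int(\hat u-u)^2(q+\hat q)\approx0$, and $\alpha\int\hat u^2(q+\hat q)$ is bounded w.h.p. By Cauchy--Schwarz and
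\eqref{eq:H3} again,
\[
\alpha\int\hat uq=\alpha\int\hat u(q-\hat q)\approx0,\qquad
{\sf c}_{\hat q}-{\sf c}_q=-\alpha\int\hat u(\hat q'-q')-\alpha\int(\hat u-u)q'\approx0 .
\]
Thus $\hat\chi$ satisfies \eqref{eq:regular} w.h.p. Moreover $\psi=\hat u/{\sf c}_{\hat q}-u/{\sf c}_q$ is bounded, with
$\bar S_\psi\approx0$ and $\alpha\int\psi q\approx0$. By \eqref{eq:H1},
\[
\int S_\psi\,d\hat\pi\le2\bar S_\psi+C\alpha\Hel^2(q_\eta*\hat\pi,q)\approx0 .
\]
Then \eqref{eq:S1}, \eqref{eq:S2} and the moment bounds on $\hat\pi$ give $\int\mu_\psi^2\,d\hat\pi\approx0$.

Let $\hat\mu$ be the mean function of $\hat\chi$. Combine these two facts with \eqref{eq:regular} and Cauchy--Schwarz:
\begin{equation}\label{eq:close}
\frac1{mn}\sum_e\Big\{\alpha\E_W\big(\hat\chi(W+a_e)-\chi(W+[a^\circ_e]_k)\big)^2
+\big(\hat\mu(a_e)-\mu([a_e^\circ]_k)\big)^2\Big\}\approx0 .
\end{equation}
When $\hat\chi=\chi$, only the last step is needed.

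\paragraph{The decomposition.} Let $B$ be the pseudo-observation minus its conditional mean, given everything free of $J$. Then
\[
F_e=\kappa^{-1}\big(w_e\hat\mu(a_e)-a_e\big).
\]
By \eqref{eq:close} we may replace $\hat\mu(a_e)$ by $f(a_e^\circ)$, where $f=\mu([\cdot]_k)$, and $a_e$ by $a_e^\circ$. By Lemma
\ref{lem:score}, $\E f(\bar a)\approx0$ and $\E f'(\bar a)\approx1$. Lemma \ref{lem:forms}(iii) now shows that $F$ is negligible.

The entries of $B$ are $O(r^{-1/2})$, with variances at most $C(1+a_e^2)/(|J|^2n)$. For weights $0\le y_j\le\bar y$ and $t\ge1$, the
exponential moments of the rows of $a$ give
\[
\sum_j(1+a_{ij}^2)\,y_j\le2t^2\sum_jy_j+Cn\bar y\,e^{-t/C}.
\]
The same holds for the columns. Substituting in \eqref{eq:norm} proves (a).

For (b), compute the conditional variance as in \eqref{eq:stab}, with $h^*=h^\circ$. For fixed $k$, the differences $h-h^\circ$ and
$A-A^\circ$ contribute $o(1)$ as $n\to\infty$. The remaining term is at most a constant times the left side of \eqref{eq:close}. \qed

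\subsection{The scale}

\begin{lemma}\label{lem:scale}
Under the assumptions of Theorem \ref{thm:dense}, there is a constant $C$ such that $C^{-1}\le\hat s/\sqrt{\tau_n}\le C$ w.h.p.
\end{lemma}

\begin{proof}
Work in units in which $\tau_n=1$, and let $\tau=\lim\|X\|_2^2\le M^2$ along a subsequence. Let $f_i=g_i*\varphi_{s^2/2}$, where $g_1,g_2$
are themselves convolutions with $\varphi_{s^2/2}$. Rescale to $s=1$, and use \eqref{eq:H2} and \eqref{eq:H3} with $\eta=1$ and $R=3$.
This gives
\[
s\sqrt{I[f_1]}\le\sqrt2\,s\sqrt{I[f_2]}+C\,\Hel(g_1,g_2),
\]
with a universal constant $C$.

Fix $c>0$. The bound \eqref{eq:kde} holds with center $0$, all the observed entries, and $\eta=c^2$. Further convolution decreases the
Hellinger distance. So w.h.p., simultaneously for all $s\ge c$, the quantities $(\alpha s^2I[\hat f_s])^{1/2}$ and
$(\alpha s^2I(\tau+s^2))^{1/2}$ agree up to a factor $\sqrt2$ and an additive $o(1)$.

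We have $\alpha I(1)=1$. By \eqref{eq:power}, the second quantity is at most $1/2$ on $[c,2c]$ if $c$ is small. It is at least $2$ for
all $s\ge C$ if $C$ is large. For scales beyond the range of \eqref{eq:power}, the last claim holds because $\alpha_n\to\infty$. The
interval $[c,2c]$ contains a point of the dyadic grid, since $\tau_n$ is at least a negative power of $n$. Hence $c\le\hat s\le C$ w.h.p.
\end{proof}

\end{document}
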